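\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\diam}{diam}
\newcommand{\gate}{\mathfrak{g}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}

\title{Convexity in Coarse Median Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Russell, Spriano, and Tran characterized the strongly quasiconvex (Morse) subsets of hierarchically hyperbolic spaces with the bounded domain dichotomy, and asked whether such subsets are also contracting in coarse median spaces. We extend their characterization to all coarse median spaces, of finite or infinite rank: strong quasiconvexity is equivalent to contraction, to at least quadratic divergence, and to a single inequality for the median. In finite rank we prove more. Every coarse median space of finite rank is equivariantly quasi-isometric to an injective metric space, where its strongly quasiconvex subsets become strongly contracting. This was previously known under additional cubical approximation hypotheses. As applications, we remove the bounded domain dichotomy from the hierarchical characterization and describe the hyperbolically embedded subgroups of coarse median groups.
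\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A subset $Y$ of a metric space is \emph{strongly quasiconvex}, or \emph{Morse}, if quasi-geodesics with endpoints on $Y$ stay within a distance of $Y$ controlled by their constants. It is \emph{contracting} if some coarsely Lipschitz retraction onto $Y$ has bounded image on every ball whose radius is a fixed fraction of the distance from its center to $Y$. Contraction always implies strong quasiconvexity. The converse fails in general, and its validity in a given space is a sign of non-positive curvature.

The main theorem of Russell--Spriano--Tran \cite[Theorem 6.3]{RST} proves the converse for hierarchically hyperbolic spaces (HHSs) with the bounded domain dichotomy. It also characterizes strongly quasiconvex subsets by their divergence and by their projections to the associated hyperbolic spaces. Question 3 of that paper asks where else the converse holds, and proposes three candidates: CAT(0) spaces, coarse median spaces, and $\mathrm{Out}(F_n)$. Coarse median spaces, introduced by Bowditch \cite{Bow13}, carry a ternary operation $\mu$ that behaves on finite sets like the median of a CAT(0) cube complex. Every HHS is a coarse median space of finite rank.

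Much has been proved in this direction. Genevois treated CAT(0) cube complexes \cite{Gen}, and Cashen settled the CAT(0) case \cite{Cas}. Sisto--Zalloum showed that strongly quasiconvex subsets of injective metric spaces are \emph{strongly} contracting \cite{SZ}. Their theorem applies, after a quasi-isometry, to all HHSs by Haettel--Hoda--Petyt \cite{HHP}, and to the \emph{strong} coarse median spaces by Petyt--Zalloum \cite{PZ}. The latter are the finite rank coarse median spaces in which hulls of finite sets are assumed to be uniformly quasi-isometric to cube complexes. More recently, Dru\c{t}u--Spriano--Zbinden proved strong contraction of Morse quasi-geodesics in geodesic median spaces and in spaces with a bounded geodesic combing \cite{DSZ}. For general coarse median spaces, the closest result we know is that of Fioravanti--Sisto, who showed that strongly quasiconvex subsets are quasiconvex for the median \cite{FS}.

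\medskip
\noindent\textbf{Characterizing strongly quasiconvex subsets.}
Our first theorem answers the question for coarse median spaces, with no further hypothesis.

\begin{thmi}[Strong quasiconvexity and contraction]\label{intro:contracting}
Let $X$ be a coarse median space, of finite or infinite rank. A non-empty subset $Y\subseteq X$ is strongly quasiconvex if and only if it is contracting, if and only if the lower relative divergence of $X$ with respect to $Y$ is at least quadratic.
\end{thmi}

In \cite{RST}, the bridge between these properties is a pair of conditions on the hierarchy: hierarchical quasiconvexity and the orthogonal projection dichotomy. One inequality replaces both.

\begin{thmi}[The interval dichotomy]\label{intro:dichotomy}
A non-empty subset $Y$ of a coarse median space $X$ is strongly quasiconvex if and only if there is $B\geq 0$ such that, for all $y,y'\in Y$ and $x,x'\in X$,
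\[\min\bigl\{\,d\bigl(\mu(y,y',x),\mu(y,y',x')\bigr),\ d\bigl(\mu(x,x',y),Y\bigr)\bigr\}\leq B.\]
\end{thmi}

The proof also shows that it suffices to test quasi-geodesics with one fixed pair of constants, and that the contraction constant depends linearly on the outcome of that test. See Theorem \ref{thm:main}.

\medskip
\noindent\textbf{Strong contraction in finite rank.}
One cannot replace contraction by strong contraction in Theorem \ref{intro:contracting}, even for Cayley graphs of mapping class groups \cite{RV}. In finite rank one can do so after changing the metric. We say that a group $\Gamma$ of isometries \emph{coarsely preserves} $\mu$ if the distances $d(g\mu(x,y,z),\mu(gx,gy,gz))$ are bounded independently of $g\in\Gamma$ and $x,y,z\in X$.

\begin{thmi}[Injective models]\label{intro:injective}
Let $X$ be a coarse median space of finite rank, and let $\Gamma$ be a group of isometries that coarsely preserves the median. There is an injective metric space $\widehat X$ with an isometric action of $\Gamma$ and an equivariant quasi-isometry $e\colon X\to\widehat X$. A non-empty subset $Y\subseteq X$ is strongly quasiconvex if and only if $e(Y)$ is strongly contracting.
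\end{thmi}

The second assertion follows from the first by \cite{SZ}. The first removes the cubical approximation hypothesis from the theorem of Petyt--Zalloum, and it is false in infinite rank (Remark \ref{rem:l1}). Our metric is a variant of the one in \cite{HHP}, which builds on \cite{Bow20}. The new point is that it can be controlled using Bowditch's axioms alone.

By a \emph{coarse median group} we mean a finitely generated group with a coarse median that is coarsely preserved by left multiplication.

\begin{cori}\label{intro:groups}
Every coarse median space of finite rank has the Morse local-to-global property. Every coarse median group of finite rank acts properly and coboundedly on an injective metric space, and so is semihyperbolic.
\end{cori}

\noindent\textbf{Applications.}
For HHSs, Theorem \ref{intro:contracting} can already be deduced from \cite{HHP,SZ}. Theorem \ref{intro:dichotomy} shows that the remaining, hierarchical, part of the characterization in \cite{RST} needs no extra hypothesis either.

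\begin{cori}\label{intro:HHS}
A non-empty subset of an arbitrary HHS is strongly quasiconvex if and only if it is hierarchically quasiconvex and has the orthogonal projection dichotomy.
\end{cori}

Finally, we extend \cite[Theorem 6.31]{Gen} and \cite[Theorem 8.1]{RST}, which concern cubical and hierarchically hyperbolic groups.

\begin{thmi}[Hyperbolically embedded subgroups]\label{intro:embedded}
In a coarse median group of any rank, a finite collection of subgroups is hyperbolically embedded if and only if it is almost malnormal and its members are strongly quasiconvex.
\end{thmi}

\subsection{Open questions}
We have not been able to decide whether the strong contraction in Theorem \ref{intro:injective} survives in infinite rank.

\begin{ques}
Is every coarse median space quasi-isometric to a geodesic space in which all strongly quasiconvex subsets are strongly contracting?
\end{ques}

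Our methods also say nothing about the last of the three cases proposed in \cite{RST}.

\begin{ques}
Are strongly quasiconvex subsets of $\mathrm{Out}(F_n)$ contracting?
\end{ques}

\subsection{Outline of the paper}
Section \ref{sec:background} fixes definitions and collects the results we quote. Theorems \ref{intro:contracting} and \ref{intro:dichotomy} are proved in Section \ref{sec:characterization}. Section \ref{sec:injective}, which is independent of it, proves Theorem \ref{intro:injective} and Corollary \ref{intro:groups}. Sections \ref{sec:HHS} and \ref{sec:embedded} contain the two applications.

\section{Coarse geometry and coarse medians}\label{sec:background}

\subsection{Strong quasiconvexity, contraction, and divergence}
All ambient spaces are quasi-geodesic, and $N_r(Y)$ denotes the closed $r$--neighborhood of $Y$.

\begin{defn}
Let $Y$ be a non-empty subset of $X$.
\begin{enumerate}
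\item $Y$ is \emph{$Q$--strongly quasiconvex} if, for all $\lambda$ and $\epsilon$, every $(\lambda,\epsilon)$--quasi-geodesic with endpoints on $Y$ lies in $N_{Q(\lambda,\epsilon)}(Y)$.
\item $Y$ is \emph{$(A,D)$--contracting}, where $0<A\leq 1\leq D$, if there is a $(D,D)$--coarsely Lipschitz map $\gate\colon X\to Y$ that moves points of $Y$ by at most $D$ and sends the ball of radius $A\,d(x,Y)$ about each $x\in X$ to a set of diameter at most $D$.
\item $Y$ is \emph{strongly contracting} if the closest point projection $x\mapsto\{y\in Y: d(x,y)\leq d(x,Y)+1\}$ sends all balls disjoint from $Y$ to sets of uniformly bounded diameter.
\end{enumerate}
\end{defn}

Suppose $X$ is geodesic. Consider pairs of points at distance $r$ from $Y$, at distance at least $nr$ from each other, and connected outside the open $r$--neighborhood of $Y$. Let $\mathrm{div}^n_\rho(r)\in[0,\infty]$ be the infimal length of a path that joins such a pair outside the open $\rho r$--neighborhood of $Y$. These functions, for $n\geq 2$ and $\rho\in(0,1]$, form the \emph{lower relative divergence}. It is \emph{completely superlinear} if there is $n\geq 3$ with $\mathrm{div}^n_\rho(r)/r\to\infty$ for all $\rho$. It is \emph{at least quadratic} if there is $M$ with $\liminf_{r\to\infty}\mathrm{div}^{Mn}_\rho(r)/r^2>0$ for all $n$ and $\rho$.

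Apart from strong contraction, all these properties are invariant under quasi-isometries. In particular, the divergence conditions make sense in quasi-geodesic spaces.

\begin{thm}[{\cite{Tran}, \cite[Section 3]{RST}}]\label{thm:general}
For a subset of a quasi-geodesic space, contraction implies at least quadratic divergence, which implies completely superlinear divergence, which implies strong quasiconvexity. The contraction constants and the quasi-geodesic constants of the space determine the gauge $Q$.
\end{thm}

\subsection{Median algebras}
A \emph{median algebra} is a set with a ternary operation $\mu$ that embeds in a power of $\{0,1\}$ with the majority operation. The \emph{interval} $[a,b]$ is the image of $\mu(a,b,\cdot)$, and a subset is \emph{convex} if it contains the interval between any two of its points. A \emph{wall} is a partition into two non-empty convex sets. Two walls \emph{cross} if all four intersections of their sides are non-empty. The \emph{rank} is the largest $\nu$ such that $\{0,1\}^\nu$ embeds as a subalgebra. We write $J(A)=\bigcup_{a,b\in A}[a,b]$.

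We use the following standard facts; see \cite{Bow13}.
\begin{itemize}
\item Disjoint non-empty convex sets are separated by a wall.
\item Finitely many pairwise intersecting convex sets have a common point.
\item In rank at most $\nu$, there are no $\nu+1$ pairwise crossing walls, and the convex hull of any set $A$ is $J^\nu(A)$.
\end{itemize}

\subsection{Coarse median spaces}

\begin{defn}[\cite{Bow13}]\label{defn:cm}
A \emph{coarse median} on $X$ is a coarsely Lipschitz map $\mu\colon X^3\to X$ for which there is a function $h$ with the following property. For every finite $F\subseteq X$ there are a finite median algebra $\Pi$ and maps $\pi\colon F\to\Pi$ and $\lambda\colon\Pi\to X$ such that
\[d(x,\lambda\pi x)\leq h(|F|)\quad\text{and}\quad d\bigl(\lambda\mu(a,b,c),\mu(\lambda a,\lambda b,\lambda c)\bigr)\leq h(|F|)\]
for all $x\in F$ and $a,b,c\in\Pi$. It has \emph{rank at most $\nu$} if $\Pi$ can always be chosen of rank at most $\nu$.
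\end{defn}

Joining points of $X$ by an edge when their distance is at most a suitable constant gives a connected graph. Its metric is quasi-isometric to $d$ and is preserved by all isometries of $X$. This change of metric alters the constants in our statements at most affinely. A bounded perturbation makes $\mu$ symmetric with $\mu(x,x,y)=x$ \cite{Bow13}.

\emph{From now on, $X$ is the vertex set of a connected graph, $\mu$ is symmetric, $\mu(x,x,y)=x$, and $\mu$ is $K$--Lipschitz in each variable for some $K\geq1$.} Finite sequences of points are regarded as paths by means of step functions.

We define $[a,b]$ and $J(A)$ in $X$ by the same formulas as above. A subset $Y$ is \emph{$Q$--median quasiconvex} if $J(Y)\subseteq N_Q(Y)$.

Let $\tau$ be an expression built from $\mu$. By induction on its length, $\lambda\tau(\pi x_1,\dots,\pi x_n)$ is uniformly close to $\tau(x_1,\dots,x_n)$. Hence \emph{an identity that holds for the majority operation on $\{0,1\}$ holds in $X$ up to a bounded error}. We need only finitely many identities, and we fix $C\geq 1$ bounding all their errors. We write $a\approx b$ for $d(a,b)\leq C$. To verify an identity, we treat the points as bits. A hypothesis $z\in[a,b]$ then means that $z$ stands for an expression $\mu(a,b,z_0)$.

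\begin{lem}\label{lem:basic}
Let $a,b\in X$.
\begin{enumerate}
\item The interval $[a,b]$ lies within distance $Kd(a,b)$ of $a$. It contains a sequence from $a$ to $b$ with $d(a,b)$ steps, each of size at most $K$.
\item If $z\in[a,b]$, then $\mu(a,b,z)\approx z$. Moreover, $[a,b]$ is $C$--median quasiconvex.
\item If $Y$ is $Q$--median quasiconvex, $y\in Y$, and $\mu(y,x,z)\approx z$, then
\[d(z,Y)\leq Kd(x,Y)+Q+C.\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), compare $\mu(a,b,x)$ with $\mu(a,a,x)=a$, and apply $\mu(a,b,\cdot)$ to a geodesic from $a$ to $b$. Item (2) expresses the convexity of intervals in median algebras by two identities. For (3), replace $x$ in $\mu(y,x,z)$ by a closest point of $Y$.
\end{proof}

\subsection{Summary of constants}
Throughout, $K$ is the Lipschitz constant of $\mu$ and $C$ is the error in median identities. In Section \ref{sec:characterization}, these and the constants implicit in $O(\cdot)$ depend only on $K$ and $h$. In Section \ref{sec:injective}, $C$ may also depend on the rank $\nu$.

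\section{Characterization of strongly quasiconvex subsets}\label{sec:characterization}

\begin{defn}[Interval dichotomy]
A subset $Y\subseteq X$ has the \emph{$B$--interval dichotomy} if, for all $y,y'\in Y$ and $x,x'\in X$,
\[d\bigl(\mu(y,y',x),\mu(y,y',x')\bigr)\leq B\quad\text{or}\quad d\bigl(\mu(x,x',y),Y\bigr)\leq B.\]
\end{defn}

Thus an interval $[x,x']$ either casts a small shadow on $[y,y']$ or comes close to $Y$. The next theorem contains Theorems \ref{intro:contracting} and \ref{intro:dichotomy}.

\begin{thm}[Characterization of strong quasiconvexity]\label{thm:main}
Let $X$ be a coarse median space. There is $\Lambda$, depending only on $K$ and $h$, such that the following are equivalent for non-empty $Y\subseteq X$.
\begin{enumerate}
\item $Y$ is contracting.
\item The lower relative divergence of $X$ with respect to $Y$ is at least quadratic.
\item The lower relative divergence of $X$ with respect to $Y$ is completely superlinear.
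\item $Y$ is strongly quasiconvex.
\item For some $R$, all $(\Lambda,\Lambda)$--quasi-geodesics with endpoints on $Y$ lie in $N_R(Y)$.
\item For some $B$, the set $Y$ has the $B$--interval dichotomy.
\end{enumerate}
The constants in (1), (4), (5), and (6) determine one another. If (5) holds, then $Y$ is $\bigl(\frac1{2K},O(R+1)\bigr)$--contracting.
\end{thm}

Theorem \ref{thm:general} gives $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$, and $(4)\Rightarrow(5)$ is trivial. The next two subsections prove $(5)\Rightarrow(6)$ and $(6)\Rightarrow(1)$, with the stated bounds. For injective spaces, an analogue of condition (5) appears in \cite{SZ}.

\subsection{Strongly quasiconvex subsets have the interval dichotomy}

We begin with two consequences of (5). The first is due to Fioravanti--Sisto \cite[Section 3]{FS}; we include a proof to keep track of the constants.

\begin{lem}\label{lem:qc}
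There is an integer $\Lambda\geq 2K$, depending only on $K$ and $h$, such that every subset satisfying (5) is $R$--median quasiconvex.
\end{lem}

\begin{proof}
Call a sequence a \emph{chain} if its steps have size at most $K+C$. Any $z,z'\in[a,b]$ are joined by a chain in $[a,b]$ with at most $d(z,z')+2$ steps, obtained by applying $\mu(a,b,\cdot)$ to a geodesic and using Lemma \ref{lem:basic}(2). So a chain $(z_i)$ from $a$ to $b$ in $[a,b]$ with the fewest steps satisfies $|i-j|\leq d(z_i,z_j)+2$.

Let $y,y'\in Y$ and $w\in[y,y']$. Concatenate such chains from $y$ to $w$ and from $w$ to $y'$. For $z\in[y,w]$ and $z'\in[w,y']$ we have $\mu(z,z',w)\approx w$. Indeed, for bits, $z\neq w$ forces $y\neq w$, hence $y'=w$ and $z'=w$. Therefore $d(z,w)$ and $d(z',w)$ are at most $Kd(z,z')+C$. The concatenation is thus a $(\Lambda,\Lambda)$--quasi-geodesic for a uniform $\Lambda$, and $w\in N_R(Y)$.
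\end{proof}

We fix this $\Lambda$. The second consequence is a form of the familiar principle that detours around a Morse set are long; compare \cite{DMS,Tran}.

\begin{lem}\label{lem:detour}
Suppose $Y$ satisfies (5). If $v$ and $v'$ are joined by an edge path of length $\ell$ disjoint from $N_R(Y)$, then
\[d(v,v')\leq 2d(v,Y)+2d(v',Y)+\ell/\Lambda.\]
\end{lem}

\begin{proof}
Give weight $\Lambda$ to edges with both ends in $N_R(Y)$ and weight $1$ to all others. Let $y,y'\in Y$ be closest to $v,v'$, and let $\gamma$ be a path of least weight from $y$ to $y'$. Each subpath of $\gamma$ has length at most $\Lambda$ times the distance between its ends. Hence $\gamma\subseteq N_R(Y)$, and its weight is at least $\Lambda d(y,y')$. Comparison with the path through $v$ and $v'$ gives
\[\Lambda d(y,y')\leq\Lambda d(v,Y)+\ell+\Lambda d(v',Y).\]
Now apply the triangle inequality.
\end{proof}

The idea of the next proof is to slide the interval $[x,x']$ towards $Y$, keeping its shadow on $[y,y']$ fixed, until it becomes a short detour.

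\begin{prop}\label{prop:dichotomy}
If $Y$ satisfies (5), then $Y$ has the $B$--interval dichotomy with $B=O(R+1)$.
\end{prop}

\begin{proof}
Let $y,y'\in Y$ and $x,x'\in X$, and put
\[p=\mu(y,y',x),\qquad p'=\mu(y,y',x'),\qquad u=\mu(x,x',y).\]
Let $s=K(R+K)+R+C$. We assume $d(u,Y)>s$ and show that $d(p,p')=O(R+1)$.

By Lemma \ref{lem:basic}(1), there is $t\in[y,u]$ with $s<d(t,Y)\leq s+K$. Set
\[v=\mu(x,p,t),\qquad v'=\mu(x',p',t).\]
We have the identities
\begin{gather}
\mu(y,y',v)\approx p,\qquad \mu(y,y',v')\approx p',\label{eq:shadow}\\
\mu(y,w,t)\approx t\quad\text{for all }w\in[v,v'].\label{eq:height}
\end{gather}
For bits, \eqref{eq:shadow} is clear if $y=y'$; otherwise $p=x=v$ and $p'=x'=v'$. Likewise \eqref{eq:height} is clear if $t=y$; otherwise $u=t$, so $x=x'=t$ and $v=v'=w=t$.

By \eqref{eq:height} and Lemmas \ref{lem:basic}(3) and \ref{lem:qc}, each $w\in[v,v']$ satisfies $s<Kd(w,Y)+R+C$, that is, $d(w,Y)>R+K$. Filling in the sequence from Lemma \ref{lem:basic}(1) by geodesics therefore gives an edge path from $v$ to $v'$, of length at most $Kd(v,v')$, that misses $N_R(Y)$. Since $\Lambda\geq 2K$, Lemma \ref{lem:detour} yields
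\[d(v,v')\leq 4d(v,Y)+4d(v',Y).\]

Both $p$ and $p'$ lie in $N_R(Y)$. Replacing $p$, $p'$, and $t$ by closest points of $Y$ shows that $v$ and $v'$ are within $K(R+s+K)+R$ of $Y$. So $d(v,v')=O(R+1)$, and \eqref{eq:shadow} gives $d(p,p')\leq Kd(v,v')+2C=O(R+1)$.
\end{proof}

\subsection{The interval dichotomy implies contraction}

Without a hierarchy or a bound on the rank, we have no gate map onto $Y$ to start from. We build one from the dichotomy. Item (3) below is a bounded geodesic image property for intervals.

\begin{prop}\label{prop:gate}
Suppose $Y$ has the $B$--interval dichotomy. Then $Y$ is $(B+C)$--median quasiconvex. Moreover, there are $D=O(B+1)$ and a retraction $\gate\colon X\to Y$ such that the following hold for all $x,x'\in X$ and $y,y'\in Y$.
\begin{enumerate}
\item $d\bigl(\mu(y,y',x),\mu(y,y',\gate x)\bigr)\leq D$.
\item $d(\gate x,\gate x')\leq Kd(x,x')+D$.
\item If $d(\gate x,\gate x')>D$, then $d\bigl(\gate x,\mu(x,x',\gate x)\bigr)\leq D$.
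\item The map $\gate$ shows that $Y$ is $\bigl(\frac1{2K},4D\bigr)$--contracting.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w\in[y,y']$ and $w'=\mu(y,y',w)\approx w$. For $x=y'$ and $x'=w$, the dichotomy says that $d(y',w')\leq B$ or $d(w',Y)\leq B$. So $Y$ is $Q$--median quasiconvex for $Q=B+C$.

Put $s=KB+Q+C$, fix $y_0\in Y$, and let $x\in X$. If $d(x,Y)\leq s$, set $z=x$. Otherwise, choose $z\in[y_0,x]$ with $s<d(z,Y)\leq s+K$. Define $\gate x$ to be a point of $Y$ closest to $z$. Then $\gate$ fixes $Y$ pointwise.

We claim that $d(\mu(y,y',x),\mu(y,y',z))\leq B$ for all $y,y'\in Y$. We may assume $d(x,Y)>s$. Let $u=\mu(x,z,y)$. Then $\mu(y_0,u,z)\approx z$, because for bits $z\neq y_0$ forces $x=z$ and so $u=z$. Lemma \ref{lem:basic}(3) gives $s<Kd(u,Y)+Q+C$. Thus $d(u,Y)>B$, and the claim follows from the dichotomy. Consequently
\begin{equation}\label{eq:gate}
d\bigl(\mu(y,y',x),\mu(y,y',\gate x)\bigr)\leq D_0:=B+K(s+K).
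\end{equation}
Let $D=2D_0+KB+C$. Then (1) holds.

Now take $y=\gate x$ and $y'=\gate x'$. Applying \eqref{eq:gate} to $x$ and to $x'$ gives
\[d(\gate x,\gate x')\leq d\bigl(\mu(y,y',x),\mu(y,y',x')\bigr)+2D_0,\]
which proves (2). If $d(\gate x,\gate x')>D$, the same inequality and the dichotomy show that $u=\mu(x,x',\gate x)$ is within $B$ of some $y_1\in Y$. By \eqref{eq:gate}, the point $\gate x$ is within $D_0$ of $\mu(\gate x,y_1,x)$. This point is within $KB$ of $\mu(\gate x,u,x)\approx u$, which proves (3).

For (4), let $d(x,x')\leq d(x,Y)/2K$. If $d(\gate x,\gate x')>D$, then (3) and Lemma \ref{lem:basic}(1) give
\[d(x,Y)\leq Kd(x,x')+D\leq\tfrac12d(x,Y)+D.\]
Then $d(x,x')\leq D/K$, and (2) gives $d(\gate x,\gate x')\leq 2D$. So the image of the ball lies within $2D$ of $\gate x$. Since $D\geq K$, the Lipschitz condition follows from (2).
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

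\section{Constructing injective metrics with height functions}\label{sec:injective}

In this section $X$ has rank at most $\nu$, where $1\leq \nu<\infty$. The group $\Gamma$ acts on $X$ by isometries and preserves $\mu$ up to an error $E$. Recall that a metric space is \emph{injective} if every family of closed balls $B(x_i,t_i)$ with $d(x_i,x_j)\leq t_i+t_j$ has a common point. We prove the following coarse version for $X$.

\begin{thm}[A coarsely injective metric]\label{thm:sigma}
There are a $\Gamma$--invariant metric $\sigma$ on $X$ and constants $L$ and $R$ such that:
\begin{enumerate}
\item $\sigma\leq d\leq L\sigma$;
\item if points $x_i\in X$ and numbers $t_i\geq0$ satisfy $\sigma(x_i,x_j)\leq t_i+t_j$ for all $i,j$, then there is $w\in X$ with $\sigma(w,x_i)\leq t_i+R$ for all $i$.
\end{enumerate}
\end{thm}

There are three steps. We first prove a Helly property, which supplies gates. We then define $\sigma$ and show that it is large whenever $d$ is large. Finally, gates allow us to shorten a $\sigma$--distance by one with a move of bounded size. Each such move depends only on the current pair of points, so no errors accumulate.

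\subsection{Hulls, the Helly property, and gates}

The following lemma is Bowditch's construction of coarse hulls \cite[Proposition 6.2]{BowHulls}.

\begin{lem}\label{lem:hull}
There is $Q_0$ such that $J^\nu(A)$ is $Q_0$--median quasiconvex for every $A\subseteq X$.
\end{lem}

\begin{proof}
A point $w\in J^{\nu+1}(A)$ is the value of an expression in a set $F$ of at most $2^{\nu+2}$ points. Apply Definition \ref{defn:cm} to $F$. The value $\bar w$ of the same expression in $\Pi$ lies in the convex hull of $\pi(A\cap F)$, which is $J^\nu(\pi(A\cap F))$. Hence $\lambda\bar w$ is uniformly close both to $w$ and to $J^\nu(A)$.
\end{proof}

We use one result on asymptotic cones, in which the base points and scaling factors are arbitrary.

\begin{thm}[{\cite[Theorem 2.3]{Bow13}, \cite[Theorem 6.9]{Bow18}; see also \cite{Zei}}]\label{thm:cone}
Let $M$ be an asymptotic cone of $X$. The limit of $\mu$ makes $M$ a median algebra of rank at most $\nu$. There is a metric $\varrho$ on $M$, bi-Lipschitz to the cone metric, such that $c\in[a,b]$ if and only if $\varrho(a,c)+\varrho(c,b)=\varrho(a,b)$.
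\end{thm}

Thus $(M,\varrho)$ is a complete median metric space. In such a space, each non-empty closed convex set $Z$ has a $1$--Lipschitz \emph{gate map} $g_Z\colon M\to Z$, characterized by $g_Z(a)\in[a,z]$ for all $z\in Z$ \cite[Section 2]{CDH}.

Versions of the next statement were proved for hyperbolic spaces in \cite{CDV} and for HHSs in \cite{HHP}.

\begin{prop}[Coarse Helly property]\label{prop:helly}
For every $Q$ there is $R$ with the following property. Let $\mc Z$ be a family of non-empty $Q$--median quasiconvex subsets of $X$, pairwise at distance at most $Q$, one of which is bounded. Then some point of $X$ is within $R$ of every member of $\mc Z$.
\end{prop}

\begin{proof}
For such a family, $x\mapsto\sup_{Z\in\mc Z}d(x,Z)$ takes finite integer values. If the statement fails, there are families $\mc Z_n$ for which this function has minimum $\delta_n\to\infty$, attained at some $a_n$. Let $M$ be an asymptotic cone with base point $a=(a_n)$ and scaling factors $\delta_n$. Let $\mc Z_\infty$ consist of the ultralimits of all sequences $Z_n\in\mc Z_n$.

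The members of $\mc Z_\infty$ are closed and convex, and they lie within a common $\varrho$--distance $T$ of $a$. They also intersect pairwise. To see this, let $z\in Z_n$ be within $Q$ of $Z_n'$, and let $b\in Z_n$ and $b'\in Z'_n$ be within $\delta_n$ of $a_n$. Then $\mu(b,b',z)$ is within $(K+1)Q$ of both sets, and within $2K\delta_n$ of $b$.

For finite $F\subseteq\mc Z_\infty$, let $a_F$ be the gate of $a$ in the non-empty set $\bigcap F$, with $a_\emptyset=a$. We claim that $\varrho(a,a_F)\leq\nu T$. We may assume that $a_{F'}\neq a_F$ for all proper subsets $F'$ of $F$. For $Z\in F$, the point $b_Z=a_{F-\{Z\}}$ then lies outside $Z$, so some wall $W_Z$ separates it from $Z$. Since $b_Z\in[a,a_F]$, the point $a$ is on the same side as $b_Z$. For $Z\neq Z'$, the points $a,b_Z,b_{Z'},a_F$ therefore show that $W_Z$ and $W_{Z'}$ cross. Hence $|F|\leq\nu$. Now apply to $a$ the gate maps of the members of $F$ in turn. Each map preserves every convex set that meets its image, and increases the distance from $a$ by at most $T$. We arrive at a point of $\bigcap F$ within $\nu T$ of $a$, which proves the claim.

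If $F\subseteq F'$, then $a_F\in[a,a_{F'}]$, so $\varrho(a_F,a_{F'})=\varrho(a,a_{F'})-\varrho(a,a_F)$. By the claim, the net $(a_F)$ is Cauchy. Its limit $b=(b_n)$ lies in every member of $\mc Z_\infty$. However, the definition of $\delta_n$ provides $Z_n\in\mc Z_n$ with $d(b_n,Z_n)\geq\delta_n$, and the ultralimit of these sets does not contain $b$.
\end{proof}

\begin{cor}[Gates]\label{cor:gates}
There is $Q_1$ such that, for every non-empty $A\subseteq X$ and every $x\in X$, some $z\in J^\nu(A)$ is within $Q_1$ of $[x,w]$ for all $w\in J^\nu(A)$.
\end{cor}

\begin{proof}
The set $J^\nu(A)$ and the bounded sets $[x,w]$, for $w\in J^\nu(A)$, are uniformly median quasiconvex and intersect pairwise. Apply Proposition \ref{prop:helly}, and move the resulting point into $J^\nu(A)$.
\end{proof}

We call such a point $z$ a \emph{gate} of $x$ in $J^\nu(A)$.

\subsection{Height functions}

To obtain exact invariance, put $I(x,y)=\bigcup_{g\in\Gamma}g^{-1}[gx,gy]$. Then $gI(x,y)=I(gx,gy)$ and $[x,y]\subseteq I(x,y)\subseteq N_E([x,y])$.

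\begin{defn}[Height function]
A \emph{height function} is a $1$--Lipschitz map $\phi\colon X\to\mathbb Z$ such that
\[\min\{\phi(x),\phi(y)\}-1\leq\phi(w)\leq\max\{\phi(x),\phi(y)\}+1\]
whenever $w\in I(x,y)$. Let $\sigma(x,y)$ be the maximum of $\phi(y)-\phi(x)$ over all height functions $\phi$.
\end{defn}

Height functions are an integer-valued version of the contractions of \cite{HHP}. They are preserved by adding integers, by changing sign, and by the action of $\Gamma$, and they include all functions with values in $\{0,1\}$. Hence $\sigma$ is a $\Gamma$--invariant, integer-valued metric with $\sigma\leq d$.

The use of integers makes gluing exact, in the spirit of the gluable chains of walls in \cite{PZ}.

\begin{lem}[Gluing]\label{lem:glue}
If $\phi$ and $\psi$ are height functions with $\{\phi\geq0\}\subseteq\{\psi\geq0\}$, then $\chi=\max\{\phi,0\}+\min\{\psi,0\}$ is a height function.
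\end{lem}

\begin{proof}
Write $A\succ A'$ if the following three conditions hold: $N_1(A')\subseteq A$; $I(x,y)\subseteq A$ for all $x,y\in A'$; and $I(x,y)\cap A'=\emptyset$ for all $x,y\notin A$. This relation persists when $A$ is enlarged. A map $\chi\colon X\to\mathbb Z$ is a height function exactly when $\{\chi\geq j\}\succ\{\chi\geq j+1\}$ for all $j$.

In our case, $\{\chi\geq j\}$ equals $\{\phi\geq j\}$ for $j\geq1$ and $\{\psi\geq j\}$ for $j\leq0$. So only $j=0$ needs checking, and there $\{\psi\geq0\}\supseteq\{\phi\geq0\}\succ\{\phi\geq1\}$.
\end{proof}

We next construct height functions. The bound on the rank yields an interval that is much longer than it is wide, and the logarithm of the distance along it gives the function we need.

\begin{prop}\label{prop:proper}
For every $m\geq1$ there is $r$ such that $d(x,y)>r$ implies $\sigma(x,y)\geq m$.
\end{prop}

\begin{proof}
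Call a pair $(p,q)$ \emph{$s$--thin} if, for all $u,v\in[p,q]$, one of $u$ and $v$ is within $s$ of $\mu(p,u,v)$. We will choose constants $s_0>s_1>\dots>s_\nu\geq 1$ and take $r=s_0$. Suppose $d(x,y)>s_0$.

\medskip
\noindent\textbf{Finding a thin pair.}
Let $(p_0,q_0)=(x,y)$. If $i<\nu$ and $(p_i,q_i)$ is not $s_{i+1}$--thin, choose $q_{i+1},v_{i+1}\in[p_i,q_i]$ that are both at distance more than $s_{i+1}$ from
\[p_{i+1}=\mu(p_i,q_{i+1},v_{i+1}).\]
All these points are given by fixed expressions in $x$, $y$, and at most $2\nu$ further points.

Evaluate these expressions in any median algebra. If a wall separates $p_{i+1}$ from $q_{i+1}$, then $p_i$ and $v_{i+1}$ lie on the side of $p_{i+1}$. Since $q_{i+1}\in[p_i,q_i]$, the point $q_i$ lies on the other side. The same holds with $q_{i+1}$ and $v_{i+1}$ exchanged. By induction, a wall separating $p_j$ from $q_j$ or from $v_j$ also separates $p_i$ from $q_i$ for all $i<j$, with $p_i$ on the side of $p_j$. In particular, in $X$ we have
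\begin{equation}\label{eq:ends}
\mu(p_i,q_i,x)\approx p_i\quad\text{and}\quad\mu(p_i,q_i,y)\approx q_i.
\end{equation}

Suppose the process reaches $(p_\nu,q_\nu)$. Evaluate the expressions in a median algebra $\Pi$ of rank at most $\nu$ given by Definition \ref{defn:cm}. Fix $s_\nu$ so large, in terms of $K$, $h$, and $\nu$, that in $\Pi$ we must have $p_\nu\neq q_\nu$ and $p_i\neq v_i$ for $1\leq i\leq\nu$. Let $W_i$ be a wall separating $p_i$ from $v_i$, and let $W_{\nu+1}$ be a wall separating $p_\nu$ from $q_\nu$. For $i<j$, the previous paragraph shows that
\begin{itemize}
\item $W_i$ separates $\{p_i,q_i\}$ from $\{v_i,q_{i-1}\}$;
\item $W_j$ separates $\{p_i,v_i\}$ from $\{q_i,q_{i-1}\}$.
\end{itemize}
These $\nu+1$ walls therefore cross pairwise, which is impossible. So for some $i<\nu$, the pair $(p,q)=(p_i,q_i)$ is $s_{i+1}$--thin, and $d(p,q)>s_i$.

\medskip
\noindent\textbf{Building the function.}
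Put $s=s_{i+1}$, $f=\mu(p,q,\cdot)$, and
\[\theta(z)=\log\bigl(s+d(p,f(z))\bigr).\]
The function $\theta$ is $\log(1+K)$--Lipschitz. Let $w=\mu(z,z',w_0)\in[z,z']$, and write $u=f(z)$, $v=f(z')$, and $o=\mu(p,u,v)$. The identities $f(w)\approx\mu(u,v,w_0)$ and $o\approx\mu(p,f(w),o)$ give
\[d(p,f(w))\leq Kd(p,u)+Kd(p,v)+C,\qquad d(p,o)\leq Kd(p,f(w))+C.\]
Thinness gives $\min\{d(p,u),d(p,v)\}\leq d(p,o)+s$. As $s\geq1$, it follows that $\theta(w)$ is within $\log(2K+C+2)$ of the segment between $\theta(z)$ and $\theta(z')$. Therefore $\phi=\lfloor\theta/c_0\rfloor$ is a height function, where
\[c_0=\log(2K+C+2)+(E+1)\log(1+K).\]

The constant $c_0$ does not depend on $s_0,\dots,s_\nu$. We may thus define these numbers recursively from $s_\nu$ by $s_j=C+e^{(m+1)c_0}(s_{j+1}+C)$. By \eqref{eq:ends},
\[\phi(y)-\phi(x)\geq\frac1{c_0}\log\frac{s_i-C}{s_{i+1}+C}-1=m.\qedhere\]
\end{proof}

\subsection{Coarse injectivity}

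Let $c_1=Q_1+1$, with $Q_1$ an integer as in Corollary \ref{cor:gates}, and let $c=2c_1+\nu+1$. Two properties of a height function $\phi$ follow from the definition. First,
\begin{equation}\label{eq:between}
\min\{\phi(a),\phi(b)\}-c_1\leq\phi(z)\leq\max\{\phi(a),\phi(b)\}+c_1\quad\text{if }d(z,[a,b])\leq Q_1.
\end{equation}
Second, passing from a set $A$ to $J(A)$ changes an upper or lower bound for $\phi$ by at most $1$.

\begin{lem}[Splitting]\label{lem:split}
Let $x\in A\subseteq X$, let $y\in X$, and let $z$ be a gate of $y$ in $J^\nu(A)$. Either $\sigma(z,y)\leq c$, or $y\notin A$ and
\[\sigma(z,y)\leq\sigma(x,y)-\sigma(x,X-A)+c.\]
\end{lem}

\begin{proof}
Suppose $\sigma(z,y)>c$. Choose a height function $\phi$ with
\[\phi(z)=-c_1-\nu-1\quad\text{and}\quad\phi(y)=\phi(z)+\sigma(z,y)>0.\]
For every $a\in A$, the point $z$ is within $Q_1$ of $[y,a]$, so \eqref{eq:between} gives $\phi(a)\leq-\nu-1$. Let $A'=\{\phi\geq0\}$, which contains $y$. Since $\phi\geq-\nu$ on $J^\nu(A')$, this set is disjoint from $A$.

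Let $z'$ be a gate of $x$ in $J^\nu(A')$. Then $\sigma(x,z')\geq\sigma(x,X-A)$. Choose a height function $\psi$ with
\[\psi(z')=c_1\quad\text{and}\quad\psi(x)=c_1-\sigma(x,z').\]
We claim that $\sigma(x,y)\geq\phi(y)-\psi(x)$. If $\psi(x)\geq0$, this holds because $\phi(x)<0$. If $\psi(x)<0$, then applying \eqref{eq:between} to $z'$ and the intervals $[x,w]$, for $w\in A'$, shows that $\psi\geq0$ on $A'$. Lemma \ref{lem:glue} then provides a height function $\chi$ with $\chi(y)=\phi(y)$ and $\chi(x)=\psi(x)$. This proves the claim. Finally,
\[\phi(y)-\psi(x)=\sigma(z,y)+\sigma(x,z')-c.\qedhere\]
\end{proof}

The first step of the next proof, which moves to the far end of the hull of a ball, imitates a normal cube path. \v{S}pakula--Wright used a similar move for a different purpose \cite{SW}.

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
By Proposition \ref{prop:proper}, there is $r\geq1$ such that $d(x,y)>r$ implies $\sigma(x,y)\geq c+1$. Put $L=(2K)^\nu r+r$. We claim that
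\begin{equation}\label{eq:descent}
\text{for all $x\neq y$ there is $z$ with $d(x,z)\leq L$ and $\sigma(z,y)\leq\sigma(x,y)-1$.}
\end{equation}
Let $A$ be the $d$--ball of radius $r$ about $x$, and let $z$ be a gate of $y$ in $J^\nu(A)$. Each application of $J$ multiplies the radius of a set about $x$ by at most $2K$, so $d(x,z)\leq(2K)^\nu r$. If $\sigma(z,y)\leq c$, then $d(x,y)\leq L$, and $y$ itself satisfies \eqref{eq:descent}. Otherwise, Lemma \ref{lem:split} shows that $z$ does, since $\sigma(x,X-A)\geq c+1$.

Iterating \eqref{eq:descent} gives $d\leq L\sigma$, which proves (1). It also gives
\begin{equation}\label{eq:balls}
B_\sigma(y,t+k)\subseteq N_{kL}\bigl(B_\sigma(y,t)\bigr)
\end{equation}
for all real $t\geq0$ and integers $k\geq0$. Here balls are closed, and neighborhoods are taken with respect to $d$.

For (2), let $A_i=B_\sigma(x_i,t_i)$. The definition of a height function gives $J(B_\sigma(y,t))\subseteq B_\sigma(y,t+1)$ for all $y$ and $t$. By \eqref{eq:balls}, each $A_i$ is $L$--median quasiconvex, and $J^\nu(A_i)\subseteq N_{\nu L}(A_i)$. Let $z$ be a gate of $x_j$ in $J^\nu(A_i)$. Points outside $A_i$ are at $\sigma$--distance more than $t_i$ from $x_i$, so both alternatives in Lemma \ref{lem:split} give $\sigma(z,x_j)\leq t_j+c$. By \eqref{eq:balls}, we conclude that $d(A_i,A_j)\leq(\nu+c)L$.

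The sets $A_i$ are bounded by (1). Proposition \ref{prop:helly} now yields a point $w$ within a uniform distance $R$ of all of them. Since $\sigma\leq d$, we have $\sigma(w,x_i)\leq t_i+R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:injective} and Corollary \ref{intro:groups}]
Let $\widehat X$ be the injective hull of $(X,\sigma)$. The action of $\Gamma$ extends to an isometric action on $\widehat X$ \cite{Lang}. A metric space satisfies Theorem \ref{thm:sigma}(2) for some $R$ if and only if it is coarsely dense in its injective hull \cite[Proposition 1.1]{HHP}. So the inclusion $e\colon(X,d)\to\widehat X$ is an equivariant quasi-isometry. By \cite[Theorem 1]{SZ}, a subset of an injective space is strongly quasiconvex if and only if it is strongly contracting. This proves Theorem \ref{intro:injective}.

Injective spaces have the Morse local-to-global property \cite{SZ}, which is invariant under quasi-isometries. If $X=\Gamma$ is a coarse median group, then its action on $\widehat X$ is proper and cobounded, because $e$ is an equivariant quasi-isometry. Semihyperbolicity follows from Lang's equivariant bicombing \cite{Lang}, as in \cite{HHP}.
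\end{proof}

\begin{rem}\label{rem:l1}
The space $\ell^1$, with the coordinatewise median, is a coarse median space of infinite rank that is not quasi-isometric to an injective space. Suppose it were. Embed $\ell^1_n$ linearly and isometrically in some $\ell^\infty_N$. Extending Lipschitz maps into the injective space would give a coarse retraction $\ell^\infty_N\to\ell^1_n$ with constants independent of $n$. Rescaling and taking a limit gives a Lipschitz retraction, and hence a linear projection of uniformly bounded norm \cite{Lin}. But the projection constants of $\ell^1_n$ are unbounded \cite{Gru}.
\end{rem}

\section{Strongly quasiconvex subsets of HHSs}\label{sec:HHS}

We use the axioms and notation for an HHS $(X,\mf S)$ from \cite[Definition 4.1]{RST}. By \cite[Theorem 7.3]{BHS}, the space $X$ has a coarse median such that each $\pi_U(\mu(x,y,z))$ is uniformly close to a center of the triangle in $CU$ with vertices $\pi_U(x),\pi_U(y),\pi_U(z)$.

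A subset $Y$ is \emph{$k$--hierarchically quasiconvex} if every $\pi_U(Y)$ is $k(0)$--quasiconvex, and if $d(x,Y)\leq k(\kappa)$ whenever $d_U(x,Y)\leq\kappa$ for all $U$. In any HHS this is quantitatively equivalent to median quasiconvexity \cite[Proposition 5.11]{RST}. The subset $Y$ has the \emph{$B$--orthogonal projection dichotomy} if
\[U\perp V\ \text{ and }\ \diam\pi_U(Y)>B\quad\Longrightarrow\quad\pi_V(X)\subseteq N_B(\pi_V(Y)).\]
In \cite{RST}, the space $CV$ appears in place of $\pi_V(X)$. The two versions agree under the usual normalization that the projections are uniformly coarsely onto.

Corollary \ref{intro:HHS} follows from Theorem \ref{thm:main} and the next proposition.

\begin{prop}
A non-empty subset $Y$ of an HHS has the interval dichotomy if and only if it is hierarchically quasiconvex and has the orthogonal projection dichotomy. The constants on each side determine those on the other.
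\end{prop}

\begin{proof}
Suppose $Y$ has the $B$--interval dichotomy. It is median quasiconvex by Proposition \ref{prop:gate}, and so hierarchically quasiconvex. Let $U\perp V$, let $y,y'\in Y$, and let $z\in X$. Partial realization provides $x$ and $x'$ that project uniformly close to $y$ and $y'$, respectively, in $CU$, and uniformly close to $z$ in $CV$. Then $\mu(y,y',x)$ and $\mu(y,y',x')$ project close to $y$ and $y'$ in $CU$, while $\mu(x,x',y)$ projects close to $z$ in $CV$. The projections are coarsely Lipschitz, so $\min\{d_U(y,y'),d_V(z,Y)\}$ is bounded in terms of $B$ and $\mf S$. This is the orthogonal projection dichotomy.

Conversely, suppose $Y$ is $k$--hierarchically quasiconvex and has the $B$--orthogonal projection dichotomy. Below, $O(1)$ depends only on $k$ and $\mf S$, and $T$ is large compared with $B$ and these constants. Given $y,y'\in Y$ and $x,x'\in X$, put
\begin{gather*}
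p=\mu(y,y',x),\qquad p'=\mu(y,y',x'),\qquad u=\mu(x,x',y),\\
v=\mu(x,x',p),\qquad v'=\mu(x,x',p').
\end{gather*}
Suppose $d(p,p')$ and $d(u,Y)$ are both sufficiently large in terms of $T$. The uniqueness axiom gives $U$ with $d_U(p,p')>T$, and hierarchical quasiconvexity gives $V$ with $d_V(u,Y)>T$.

In $CU$, the projections of $x$ and $x'$ to a geodesic from $y$ to $y'$ are far apart. So a geodesic from $x$ to $x'$ passes close to both, and $d_U(p,v)$ and $d_U(p',v')$ are $O(1)$.

In $CV$, a geodesic from $y$ to any point on a geodesic from $x$ to $x'$ passes close to $u$. Since $\pi_V(Y)$ is quasiconvex, the whole geodesic from $x$ to $x'$ is at distance at least $T-O(1)$ from $\pi_V(Y)$. The same then holds for a geodesic from $v$ to $v'$. On the other hand, a geodesic from $p$ to $p'$ stays within $O(1)$ of $\pi_V(Y)$. These last two geodesics are therefore at least $T-O(1)$ apart.

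We now compare $U$ and $V$. They are distinct, since $d_U(p,v)$ is small and $d_V(p,v)$ is large. If $U$ were properly nested in $V$, the bounded geodesic image axiom would force both geodesics to pass close to $\rho^U_V$, which is impossible. If $V$ were properly nested in $U$ or transverse to it, then $\rho^V_U$ would be far in $CU$ from one of the pairs $\{p,v\}$ and $\{p',v'\}$. By bounded geodesic image and consistency, that pair would have diameter $O(1)$ in $CV$, which is also impossible.

Hence $U\perp V$. But $\diam\pi_U(Y)\geq T-O(1)>B$ and $d_V(u,Y)>B$, contrary to the orthogonal projection dichotomy.
\end{proof}

\section{Hyperbolically embedded subgroups of coarse median groups}\label{sec:embedded}

We follow the strategy of \cite{Gen,RST}, using the retractions of Proposition \ref{prop:gate}. Recall that $\{H_i\}$ is \emph{almost malnormal} if $H_i\cap gH_jg^{-1}$ is finite unless $i=j$ and $g\in H_i$.

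\begin{thm}[{\cite{BBF,Sis12}, as stated in \cite[Theorem 8.2]{RST}}]\label{thm:BBF}
Let $\mc Z$ be the family of left cosets of finitely many finitely generated subgroups $H_i$ of a finitely generated group $G$. Suppose that subsets $\tau_Z(Z')\subseteq Z$ are given for distinct $Z,Z'\in\mc Z$. Let $d_Z(Z_1,Z_2)$ be the diameter of $\tau_Z(Z_1)\cup\tau_Z(Z_2)$ in the word metric of the coset $Z$. Then $\{H_i\}$ is hyperbolically embedded in $G$ provided that, for some $T$:
\begin{enumerate}
\item[(P0)] each $\tau_Z(Z')$ has diameter at most $T$;
\item[(P1)] for distinct $Z,Z_1,Z_2$, at most one of $d_Z(Z_1,Z_2)$, $d_{Z_1}(Z,Z_2)$, $d_{Z_2}(Z,Z_1)$ exceeds $T$;
\item[(P2)] for all $Z_1,Z_2$, only finitely many $Z$ have $d_Z(Z_1,Z_2)>T$;
\item[(P3)] $d_{gZ}(gZ_1,gZ_2)=d_Z(Z_1,Z_2)$ for all $g\in G$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{intro:embedded}]
In any finitely generated group, a hyperbolically embedded collection is almost malnormal \cite{DGO} and consists of strongly quasiconvex subgroups \cite{Sis16}.

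For the converse, strongly quasiconvex subgroups are finitely generated and undistorted \cite{Tran}, so we may measure all distances in $G$. The cosets $Z\in\mc Z$ are uniformly strongly quasiconvex. Hence they are $Q$--median quasiconvex and have retractions $\gate_Z$ as in Proposition \ref{prop:gate}, with $Q$ and $D$ independent of $Z$. We refer to items (1)--(3) of that proposition.

Item (1) determines $\gate_Z$ up to bounded error. Indeed, if $y$ and $y'$ are the values at $x$ of two maps satisfying (1), then $\mu(y,y',x)$ is close to both. As $G$ coarsely preserves $\mu$, the map $x\mapsto g^{-1}\gate_{gZ}(gx)$ is therefore uniformly close to $\gate_Z$. As in \cite{RST}, define
\[\tau_Z(Z')=\bigcup_{g\in G}g^{-1}\gate_{gZ}(gZ').\]
Then (P3) holds, and it suffices to check (P0)--(P2) for the sets $\gate_Z(Z')$.

(P0). If $x,x'\in Z'$ and $d(\gate_Zx,\gate_Zx')>D$, then (3) puts both projections in $Z\cap N_{D+Q}(Z')$. This set is bounded by almost malnormality \cite[Lemma 8.3]{RST}. The bound is uniform, because there are finitely many $G$--orbits of pairs of cosets at distance at most $D+Q$.

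(P1). Suppose $d_Z(Z_1,Z_2)$ is large. Choose $x_2\in Z_2$ and put $x_1=\gate_{Z_1}x_2$. By (P0) and (3), some $z\in Z$ is within $D$ of a point $w=\mu(x_1,x_2,w_0)$. Let $y=\gate_{Z_1}w$ and $f=\mu(x_1,y,\cdot)$. We have $f(x_1)=x_1$. By (1), the point $f(x_2)$ is within $D$ of $x_1$, and $f(w)$ is within $D$ of $y$. The identity $f(w)\approx\mu(f(x_1),f(x_2),w_0)$ now gives $d(y,x_1)\leq(K+1)D+C$. By (2), the point $\gate_{Z_1}z$ is uniformly close to $x_1=\gate_{Z_1}x_2$. So $d_{Z_1}(Z,Z_2)$ is uniformly bounded by (P0), and the same holds for $d_{Z_2}(Z,Z_1)$ by symmetry.

(P2). Fix $x_1\in Z_1$ and $x_2\in Z_2$. By (P0) and (3), every $Z$ for which $d_Z(Z_1,Z_2)$ is large meets the finite set $N_D([x_1,x_2])$. Only finitely many cosets do so.
\end{proof}

\end{document}
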